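\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\D{\mathbb D}
\def\pa{\partial}\def\na{\nabla}\def\Om{\Omega}\def\Ga{\Gamma}
\def\ve{\varepsilon}\def\la{\lambda}\def\be{\beta}\def\al{\alpha}\def\vp{\varphi}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cN{\mathcal N}\def\cK{\mathcal K}
\def\cH{\mathcal H}\def\cT{\mathcal T}\def\cE{\mathcal E}\def\cQ{\mathcal Q}
\def\sn{\mathsf n}\def\se{\mathsf e}\def\sk{\mathsf k}\def\ls{\lesssim}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}\def\dv{\operatorname{div}}

\begin{document}

\title{{\it A priori} estimates for a self-gravitating incompressible liquid with bounded vorticity and a rough free surface.}
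\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove {\it a priori} estimates for a two-dimensional incompressible, inviscid, self-gravitating liquid with free boundary, on a time interval which depends on the vorticity only through its maximum. The surface is assumed to have $s>27/16$ derivatives in $L^2$, and an arbitrarily small fraction of a derivative is lost. Earlier estimates for general vorticity required $s>2$ and more than one derivative of the vorticity.
\end{abstract}

\section{Introduction.}

Consider a liquid which at time $t$ fills a bounded, simply connected domain $\Om_t\subset\R^2$ with boundary $\Ga_t$. Writing $D_t=\pa_t+v\cdot\na$, its velocity $v$ and pressure $p$ obey
\begin{equation}\label{euler}
D_tv=-\na p-\na\phi,\qquad \dv v=0\quad\text{in }\Om_t,\qquad
\phi(t,x)=\frac G{2\pi}\int_{\Om_t}\log|x-y|\,dy .
\end{equation}
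The gravitational constant $G$ may be any real number. There is no surface tension and the surface is carried by the flow:
\begin{equation}\label{bc}
p=0\ \text{ on }\Ga_t,\qquad D_t\ \text{ is tangent to }\ \textstyle\bigcup_t\{t\}\times\Ga_t .
\end{equation}
Let $\tau$ be the counterclockwise unit tangent, $N$ the exterior unit normal and $\pa_\tau$ the arclength derivative on $\Ga_t$. At $t=0$ we assume the Taylor sign condition
\[
a:=-\na p\cdot N>0 .
\]
We set $\|1/a\|_{L^\infty}=\infty$ when it fails. The vorticity $\omega=\pa_1v_2-\pa_2v_1$ satisfies $D_t\omega=0$. A solution is called smooth if $\Ga_t$, $v$ and $p$ are $C^\infty$ in space and time, up to the boundary.

Let $\Lambda(t)$ be the sum of the length of $\Ga_t$, its reciprocal, and the chord-arc constant of $\Ga_t$, which is the largest ratio of the shorter arc between two points to their distance. Define
\[
E_s(t)=\|\tau\|_{H^{s-1}(\Ga_t)}+\|N\cdot\pa_\tau v\|_{H^{s-3/2}(\Ga_t)}+\|\omega\|_{L^\infty(\Om_t)}
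+\|v\|_{L^\infty(\Ga_t)}+\|1/a\|_{L^\infty}+\Lambda .
\]
For $3/2<s<2$, the trace theorem bounds the first two terms by $\Lambda$ and the $H^s$ norms of $\Ga_t$ and of $v$ in $\Om_t$. For $\rho,\delta\in(0,\frac18]$ we also use the pointwise quantities
\begin{align*}
\cA_\rho(t)&=\|\tau\|_{C^\rho(\Ga_t)}+\|v\|_{C^{1/2+\rho}(\Ga_t)}+\|\omega\|_{L^\infty}+\|1/a\|_{L^\infty}+\Lambda,\\
\cB_\delta(t)&=1+\|\tau\|_{C^{1/4+\delta}(\Ga_t)}+\|v\|_{C^{3/4+\delta}(\Ga_t)},
\end{align*}
where H\"older norms refer to Euclidean distance. Our main result is the following.

\begin{theorem}\label{main}
Let $27/16<s'<s<2$ and $E_*\ge1$. There are $T,C,\delta>0$, depending only on $s,s',G$ and $E_*$, with the following property. Every smooth solution of \eqref{euler}--\eqref{bc} on an interval $[0,T_1]\subset[0,T]$ with $E_s(0)\le E_*$ satisfies
\[
\sup_{[0,T_1]}\big(E_{s'}+\cA_{1/8}\big)+\int_0^{T_1}\cB_\delta^4\,dt\le C .
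\]
\end{theorem}

No smallness is assumed. The hypothesis does not bound the Lipschitz norm of $v$, the $L^2$ norm of the curvature, or any modulus of continuity of $\omega$. Nevertheless, for a smooth solution the pointwise bounds in the conclusion force the Lipschitz norm to be integrable:

\begin{theorem}\label{crit}
If a smooth solution on $[0,T_*)$, $T_*<\infty$, has $\sup\cA_\rho<\infty$ and $\int_0^{T_*}\cB_\delta^2\,dt<\infty$ for some $\rho,\delta\in(0,\frac18]$, then
\begin{equation}\label{lip}
\int_0^{T_*}\|\na v\|_{L^\infty(\Om_t)}+\|\tau\|_{C^{1/2}(\Ga_t)}\,dt<\infty .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $G=0$. A solution as in Theorem \ref{crit} extends smoothly past $T_*$. Smooth data with $E_s(0)\le E_*$ have a smooth solution on the whole interval $[0,T]$ of Theorem \ref{main}.
\end{corollary}

The corollary is restricted to $G=0$ because it uses a continuation theorem from \cite{IPTT}, where self-gravitation is not included. The loss from $s$ to $s'$ in Theorem \ref{main} comes from transport by a log-Lipschitz vector field. We do not treat existence or uniqueness for non-smooth data, and we do not claim that $27/16$ is optimal.

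\subsection{Background.}

Well-posedness for irrotational water waves of arbitrary size is due to Wu \cite{Wu1}. With vorticity, Christodoulou and Lindblad \cite{CL} found {\it a priori} estimates, and existence was proved by Lindblad \cite{L} and by Coutand and Shkoller \cite{CS}; see also Shatah and Zeng \cite{SZ}. Our starting point is the paper of Lindblad and Nordgren \cite{LN} on \eqref{euler}--\eqref{bc}, whose normalization is $G=-1$. They estimate $v$ in $H^5$, the flow map in $H^{5.5}$, hence the surface in $H^5$, and $\omega$ in $H^{4.5}$. Bieri, Miao, Shahshahani and Wu \cite{BMSW} later obtained long lifespans near the self-gravitating disc for zero or constant vorticity.

Low regularity has mostly been studied without self-gravitation. For general vorticity in two dimensions, the best results we know require $v$ and $\Ga_t$ to be in $H^s$ with $s>2$, so that $\omega\in H^{s-1}$ is H\"older continuous. They are due to Wang, Zhang, Zhao and Zheng \cite{WZZZ} and to Ifrim, Pineau, Tataru and Taylor \cite{IPTT}; see also \cite{KTVW}. The paper \cite{IPTT} proves Hadamard well-posedness, and continuation under \eqref{lip} and a bound like $\sup\cA_\rho<\infty$. By interpolation these two conditions imply $\cB_{\rho/2}\in L^2_t$, and Theorem \ref{crit} is the converse. Because of the ill-posedness results of Bourgain and Li \cite{BL}, one cannot expect to pass $s=2$ without a separate assumption on $\omega$. Ours is Yudovich's assumption $\omega\in L^\infty$.

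For irrotational waves the threshold was lowered to $s>2-\frac1{24}$ by Alazard, Burq and Zuily \cite{ABZ} and to $s>2-\frac18$ by Ai \cite{Ai}. Ai, Ifrim and Tataru \cite{AIT} reached $s\ge\frac74$ when a scale invariant norm is small, and Wan \cite{Wan} extended this to constant vorticity. These are full well-posedness theorems without loss. A further irrotational improvement by Strichartz estimates is announced in \cite{AIT}, but we are not aware that it has appeared. As an {\it a priori} estimate, Theorem \ref{main} goes below all of these exponents and allows arbitrary bounded vorticity.

Our proof evaluates a derivative of the Cauchy transform of $\Om_t$ on a curve just outside the liquid. The pressure drops out of the equation for this quantity, and $\omega$ is never differentiated. Several ideas are borrowed. The unknown and the parametrization of $\Ga_t$ are relatives of Wu's normal form variable and coordinate \cite{Wu2}, which were adapted to the disc in \cite{BMSW}. The control parameter $\cB_\delta^2$ is modelled on the balanced estimates of \cite{AIT}. Letting the regularity decrease in time goes back to Bahouri and Chemin \cite{BC1}. Summing Strichartz estimates over short, frequency dependent intervals is the method of \cite{BC2,Ta}, used for water waves in \cite{ABZ}.

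\section{Preliminaries.}

We identify $\R^2$ with $\C$, write $\pa=\frac12(\pa_1-i\pa_2)$, and use $dx$ for area measure. Put $\dot v=D_tv$ and $g=\na\phi$. Then $N=-i\tau$ and
\begin{equation}\label{basic}
\pa v=\tfrac i2\omega,\quad \pa\dot v=\tfrac12\tr(\na v)^2\ \text{ in }\Om_t,\qquad \dot v=-ia\tau-g\ \text{ on }\Ga_t .
\end{equation}
For $X$ smooth and $\Phi$ holomorphic on $\overline\Om_t$, Stokes' theorem gives
\begin{gather}
\int_{\Om_t}X\Phi'\,dx=\frac i2\oint_{\Ga_t}X\Phi\,d\bar z-\int_{\Om_t}\Phi\,\pa X\,dx,\label{S1}\\
\int_{\Om_t}X\Phi'\,dx=\oint_{\Ga_t}\Phi\,X\cdot N\,|dz|-\int_{\Om_t}\Phi\dv X\,dx,\label{S2}\\
\oint_{\Ga_t}\bar X\Phi\,dz=2i\int_{\Om_t}\Phi\,\overline{\pa X}\,dx.\label{S3}
\end{gather}
Fix a smooth solution, $\rho,\delta\in(0,\frac18]$ and $r\in(\frac12,1)$, and write $\cA=\cA_\rho$, $\cB=\cB_\delta$. The index $r$ plays the role of $s-1$. Implicit constants may depend on $G,\rho,\delta$, on an upper bound for $\cA$, and locally uniformly on $r$. They never depend on $\cB$.

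\subsection{Norms.}

On $\T=\R/2\pi\mathbb Z$ we write $\|\cdot\|_m$ for the $L^m$ norm, $O_m(c)$ for a function with $L^m$ norm $\ls c$, and $\vp^h=\vp(\cdot+h)$. An {\it $\ve$-average} is an operator
\[
\cT\vp=\int_\R\sk(h)\,\vp^{\ve h}\,dh
\]
with a fixed Schwartz function $\sk$. For dyadic $\la\ge1$ let $P_\la^\pm$ be the smooth Littlewood--Paley projections to the frequencies $\la/2<\pm n<2\la$. They are $\la^{-1}$-averages. Put $P_\la=P_\la^++P_\la^-$ and $P^\pm=\sum_\la P_\la^\pm$. For $0<\sigma<1$ define
\[
|\vp|_{\sigma,m}=\|\vp\|_m+\sup_h|h|^{-\sigma}\|\vp^h-\vp\|_m\sim\|\vp\|_m+\sup_\la\la^\sigma\|P_\la\vp\|_m .
\]
This is the norm of $B^\sigma_{m,\infty}$. We use the following standard facts; see \cite{Tr}. These spaces are preserved by $P^\pm$ and by bi-Lipschitz changes of variable. We have $|\vp|_{r-1/2,\infty}\ls|\vp|_{r,2}$. Multiplication by a $C^\rho$ function is bounded on $B^0_{\infty,\infty}$. Functions in the Zygmund class $B^1_{\infty,\infty}$ are log-Lipschitz.

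For a function $\vp$ on the closed unit disc $\overline\D$, let $[\vp]_{\sigma,m}$ be the $C^\sigma$ norm of the map $w\mapsto\vp(we^{i\cdot})$ from $\overline\D$ to $L^m(\T)$. For $m=\infty$ this is the usual H\"older norm. If $F$ is holomorphic, the Hardy--Littlewood theorem gives
\begin{equation}\label{HL}
[F]_{\sigma,m}+\sup_{w\in\D}(1-|w|)^{1-\sigma}\|F'(we^{i\cdot})\|_m\ls|F(e^{i\cdot})|_{\sigma,m}.
\end{equation}

\subsection{Change of variables.}

At the initial time, place the origin at the centre of a largest disc contained in the liquid. We work on time intervals so short, in terms of the bound for $\cA$, that the concentric disc of half the radius stays in $\Om_t$. Let $Z(t,\cdot):\D\to\Om_t$ be the conformal map with $Z(t,0)=0$ and $Z'(t,0)>0$. It is smooth in all variables. By the Kellogg--Warschawski theorem \cite[Chapter 3]{P}, $Z$ is bi-Lipschitz, $|Z'|\sim1$ and $[Z']_{\rho,\infty}\ls1$, with constants depending only on bounds for $\Lambda$ and $\|\tau\|_{C^\rho}$. For $\vp$ on $\overline\Om_t$ we set $[\vp]_{\sigma,m}=[\vp\circ Z]_{\sigma,m}$.

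Write $Z_\al=\pa_\al Z(t,e^{i\al})$. We parametrize $\Ga_t$ as $z(t,\be)$, $\be\in\T$, where
\[
\be=\frac1J\int_0^\al|Z_\al|^2\,d\al,\qquad J(t)=\frac1{2\pi}\int_\T|Z_\al|^2\,d\al .
\]
Unless we say otherwise, functions on $\Ga_t$ are regarded as functions of $\be$. Then $D_t=\pa_t+b\,\pa_\be$ with $b=D_t\be$, and $|z_\be|=J/|Z_\al|$. Thus
\begin{equation}\label{bdry}
D_tz=v,\qquad \dot v=-iAz_\be-g,\qquad A=A_0/J,\qquad A_0=a|Z_\al| .
\end{equation}
Define the real functions
\[
\theta=\arg z_\be,\qquad q=\Im(\bar z_\be v_\be)=-|z_\be|^2\,N\cdot\pa_\tau v .
\]
A Fourier multiplier applied to $\theta$ is understood to act on the periodic function $\theta-\be$. The quantity we shall propagate is
\[
\cN=\cN_r=|\tau|_{r,2}+|q|_{r-1/2,2}\ge1,\qquad\text{where}\quad |\tau|_{r,2}\sim1+\sup_\la\la^r\|P^-_\la\theta\|_2 .
\]
On the circle, $\log Z'$ has imaginary part $\theta-\al-\pi/2$. Since the Hilbert transform is bounded on $B^\sigma_{m,\infty}$, both $Z_\al^{\pm1}$ and $z_\be^{\pm1}$ have norm $\ls|\tau|_{\sigma,m}$ in that space. In particular
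\begin{equation}\label{zb}
|z_\be|_{\rho,\infty}\ls1,\qquad |z_\be|_{1/4+\delta,\infty}\ls\cB,\qquad |z_\be|_{r,2}\ls\cN .
\end{equation}
Functions in $C^{r-1/2}$ multiply $B^{r-1/2}_{2,\infty}$. Hence a bound for $E_s$ gives one for $\cN_{s-1}$, and bounds for $\cA$ and $\cN_r$ give one for $E_{s'}$ when $s'<r+1$.

We abbreviate
\[
\rho'=\min\Big(\rho,\frac{1-r}2\Big),\qquad \gamma=\frac{2+r}3,\qquad \cK=(\cB^2\cN)^{1/3}.
\]
By \eqref{zb} and H\"older's inequality, $|z_\be|_{\gamma-1/2,6}\ls\cK$.

\subsection{An exterior curve.}

Let $\la$ be dyadic and $\ve=1/\la$. Choose a Schwartz function $\widehat S$ with $\widehat S(x)=e^x$ for $x\le1$, and let $S$ be the multiplier $\widehat S(\ve n)$. It is an $\ve$-average whose kernel has $\int\sk=1$ and $\int h\,\sk=-i$. In particular
\begin{equation}\label{Sb}
\|S\vp-\vp\|_m+\ve\|(S\vp)_\be\|_m+\ve^2\|(S\vp)_{\be\be}\|_m\ls\ve^\sigma|\vp|_{\sigma,m}.
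\end{equation}
Put $\zeta=Sz$ and $\ell=|h|+\ve$. By Taylor's formula,
\[
\se(\be,h)=\ell^{-1}\big|z^h-\zeta-z_\be(h+i\ve)\big|+|z_\be^h-z_\be|+|\zeta_\be-z_\be|
\]
satisfies
\begin{equation}\label{e}
\|\se(\cdot,h)\|_m\ls\ell^\sigma|z_\be|_{\sigma,m}.
\end{equation}
Thus $\zeta=z+\ve|z_\be|N+O(\ve^{1+\rho})$. Whenever $\zeta$ is used we assume that $\la$ exceeds a large constant. Then $\zeta$ lies outside $\overline\Om_t$, and $|x-\zeta|\sim\ve+|x-z|$ for $x\in\overline\Om_t$.

To {\it freeze} an integral over $|h|\le\pi$ means to replace $z^h-\zeta$ by $z_\be(h+i\ve)$, and $z_\be^h,\zeta_\be$ by $z_\be$. This changes a kernel of size $\ell^{-n}$ by $O(\ell^{-n}\se)$. Frozen integrals are computed by residues. If $\cH$ is the multiplier $e^{\ve n}1_{n<0}$, then for periodic $\vp$ and $k\ge1$
\begin{equation}\label{flat}
\int_{-\pi}^\pi\frac{\vp^h\,dh}{(h+i\ve)^{k+1}}=-\frac{2\pi i}{k!}\,\pa_\be^k\cH\vp+O(\|\vp\|_1).
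\end{equation}
The error is the integral over $|h|>\pi$. Note also that
\begin{equation}\label{inv}
\la^kP_\la^-\vp=\cT P_\la^-\pa_\be^k\cH\vp\quad\text{for an $\ve$-average $\cT$.}
\end{equation}
In area integrals we substitute $x=Z(we^{i\al})$, where $z(\be)=Z(e^{i\al})$. Minkowski's inequality gives
\begin{equation}\label{area}
\Big\|\int_{\Om_t}\frac{\Psi(x,\be)}{|x-\zeta|^n}\,dx\Big\|_m\ls\int_\D\frac{\|\Psi(Z(we^{i\al}),\be(\al))\|_{L^m_\al}}{(\ve+|1-w|)^n}\,dw .
\end{equation}
Here $dw$ is area measure. A factor $X(x)-SX(\be)$ of $\Psi$ has $L^m_\al$ norm $\ls(\ve+|1-w|)^\sigma[X]_{\sigma,m}$.

\subsection{Four inequalities.}

The following lemmas are proved in the appendix. The first is a form of Young's inequality for Stieltjes integrals \cite{Y}.

\begin{lemma}\label{young}
Let $\vp,X$ be smooth on $\T$, let $\sigma,\sigma'\in(0,1)$ with $\sigma+\sigma'>1$, and put $K=|\vp-c|_{\sigma,m}|X|_{\sigma',\infty}$, where $c$ is any constant. For $h\in\R$ and any $\ve$-average $\cT$,
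\[
\int_\be^{\be+h}\vp X'=\vp\,(X^h-X)+O_m(K|h|^{\sigma+\sigma'}),\qquad
\cT(\vp X')=\vp\,\cT X'+O_m(K\ve^{\sigma+\sigma'-1}).
\]
\end{lemma}

\begin{lemma}\label{pot}
Let $0<\sigma<1$ and $|\vp|\le\vp_1+\vp_2$ on $\D$, where $\vp_1,\vp_2\ge0$, $\|\vp_1(we^{i\cdot})\|_m\le K(1-|w|)^{\sigma-1}$ and $\|\vp_2\|_{L^{2/(1-\sigma)}(\D)}\le K$. Then the area integrals $\int_\D\frac{\vp(\xi)\,d\xi}{w-\xi}$ and $\int_\D\frac{\vp(\xi)\,d\xi}{1-w\bar\xi}$ have $[\,\cdot\,]_{\sigma,m}\ls K$.
\end{lemma}

\begin{lemma}\label{loc}
Let $|\vp|_{\rho,\infty}\ls1$, and let $\psi$ be a diffeomorphism of $\T$ with $\psi'\sim1$ and $|\psi'(y+h)-\psi'(y)|\ls(|h|+\la^{-1})^\rho$. Then for $m=2,\infty$
\[
\|P_\la^-(\vp U)\|_m\ls\sum_{\nu\sim\la}\|P_\nu^-(U\circ\psi)\|_m+\la^{\frac12-\frac1m-\rho}\|U\|_2 .
\]
\end{lemma}

\begin{lemma}\label{str}
If $c_0\sim1$ and $L=(c_0|\pa_y|)^{1/2}$, then
$\|e^{\pm itL}P_\nu^-\vp\|_{L^4([0,1];L^\infty(\T))}\ls\nu^{3/8}\|P_\nu^-\vp\|_2$.
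\end{lemma}

\section{Elliptic estimates.}

All estimates in this section hold at a fixed time.

\subsection{Estimates for $\phi$.}

\begin{lemma}\label{grav}
We have $[g]_{\sigma,\infty}\ls_\sigma1$ for all $\sigma<1$. Moreover $\|g_\be\|_\infty\ls1$ and $|g_\be|_{r-1/2,\infty}\ls\cN$.
\end{lemma}

\begin{proof}
The field of a bounded density is log-Lipschitz, which gives the first bound. By the Cauchy--Pompeiu formula, in $\Om_t$
\[
\bar g=\frac G2\big(\bar x-\Phi(x)\big),\qquad \Phi(x)=\frac1{2\pi i}\oint_{\Ga_t}\frac{\bar z\,dz}{z-x},\qquad
\Phi'(x)=\frac1{2\pi i}\oint_{\Ga_t}\frac{\bar\tau^2\,dz}{z-x}.
\]
The Cauchy integral on a chord-arc curve preserves $C^\sigma$ for $0<\sigma<1$ (Plemelj--Privalov), so $|\Phi'|_{\sigma,\infty}\ls|\tau|_{\sigma,\infty}$. Use this with $\sigma=\rho$ and $\sigma=r-\frac12$ in $\bar g_\be=\frac G2(\bar z_\be-\Phi'z_\be)$.
\end{proof}

\subsection{Estimates for $v$.}

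For a smooth $X$ on $\overline\Om_t$, apply \eqref{S3} to $X-X(z(\be))$ and $\Phi=(x-\zeta)^{-3}$. Freezing and using \eqref{flat}, we get
\begin{equation}\label{pos}
|\pa_\be^2\cH\bar X|\ls\Big|\int_{\Om_t}\frac{\overline{\pa X}\,dx}{(x-\zeta)^3}\Big|+\int_{-\pi}^\pi\ell^{-3}\se\,|X^h-X|\,dh+\|X\|_\infty .
\end{equation}
By \eqref{inv} this controls $\la^2P_\la^+X=\la^2\,\overline{P_\la^-\bar X}$. Put
\[
\omega_\la=\la^{-1}\sup_\be\Big|\int_{\Om_t}\frac{\omega\,dx}{(x-\zeta)^3}\Big|\ls\|\omega\|_{L^\infty}.
\]

\begin{proposition}\label{vel}
For large $\la$,
\begin{align}
\|P_\la^+v\|_\infty&\ls\cB^2\la^{-1},\label{vplus}\\
\|P_\la v_\be\|_\infty&\ls\|P^-_\la q\|_\infty+\omega_\la+|\tau|_{r,2}\,|v|_{1/2+\rho,\infty}\,\la^{1-r-\rho}.\label{vq}
\end{align}
The constants in \eqref{vq} depend on $\cA$ only through $\Lambda$ and $\|\tau\|_{C^\rho}$. Moreover
\begin{equation}\label{vL}
|v|_{r,\infty}\ls\cN,\qquad |v|_{(1+r+\rho')/2,\,4}^2\ls\cN,\qquad |v|_{\gamma,6}\ls\cK .
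\end{equation}
\end{proposition}

\begin{proof}
Take $X=v$ in \eqref{pos}. The first term is $O(\la\omega_\la)$. The second is $\ls\cB^2\int\ell^{-2}dh\ls\cB^2\la$, which proves \eqref{vplus}. If instead we place $\se$ in $L^2$, we obtain
\[
P_\la^+v_\be=O_\infty(\omega_\la)+O_2(K),\qquad K=|\tau|_{r,2}\,|v|_{1/2+\rho,\infty}\,\la^{1/2-r-\rho}.
\]
Since $2iq=\bar z_\be v_\be-z_\be\bar v_\be$, Lemma \ref{young} gives
$2iP_\la^-q=\bar z_\be P_\la^-v_\be-z_\be\overline{P_\la^+v_\be}+O_2(K)$. Therefore
\[
P_\la v_\be=2i\,\bar z_\be^{-1}P_\la^-q+O_\infty(\omega_\la)+O_2(K).
\]
We apply a slightly wider projection, so that each term has frequency $\sim\la$. Bernstein's inequality then gives \eqref{vq}. It also follows that $P_\la v=v'+v''$ with $\|v'\|_2\ls\cN\la^{-r-1/2}$ and $\|v''\|_\infty\ls\la^{-1}$. By Bernstein's inequality and the definitions of $\cA$ and $\cB$,
\[
\|v'\|_\infty\ls\min\big(\cN\la^{-r},\ \la^{-1/2-\rho},\ \cB\la^{-3/4}\big).
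\]
Now \eqref{vL} follows from $\|v'\|_4^2\le\|v'\|_2\|v'\|_\infty$ and $\|v'\|_6^3\le\|v'\|_2\|v'\|_\infty^2$. The term $v''$ is harmless because all three indices are less than $1$.
\end{proof}

To pass to the interior, let $V=v\circ Z$. Then $\pa V=\frac i2(\omega\circ Z)Z'$ is bounded. Write
\begin{equation}\label{split}
V=V^\flat+\bar F,\qquad V^\flat=\frac1{\pi\bar w}*(1_\D\,\pa V),\qquad F\text{ holomorphic}.
\end{equation}
By Calder\'on--Zygmund theory, $\na V^\flat$ is bounded in $L^m(\D)$ for every $m<\infty$, and $V^\flat$ and its trace on the circle are bounded in the Zygmund class. So \eqref{HL} gives
\begin{equation}\label{vint}
[v]_{\sigma,m}+\sup_w(1-|w|)^{1-\sigma}\|F'(we^{i\cdot})\|_m\ls1+|v|_{\sigma,m}.
\end{equation}
In particular the integral of $\|\na V(we^{i\cdot})\|_6^2$ over $\{w\in\D:|1-w|<\varrho\}$ is $\ls\cK^2\varrho^{2\gamma}$. Summing over dyadic $\varrho$,
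\begin{equation}\label{grad6}
\int_\D\frac{\|\na V(we^{i\cdot})\|_6^2}{(\ve+|1-w|)^n}\,dw\ls\cK^2\la^{n-2\gamma},\qquad n\ge3 .
\end{equation}

\subsection{Estimates for $p$.}

The function $A_0$ in \eqref{bdry} is the analogue of Wu's coefficient $A_1$ in \cite{Wu1}.

\begin{proposition}\label{press}
We have
\begin{gather}
[\dot v]_{\rho,\infty}\ls1,\quad[\dot v]_{1/4+\delta,\infty}\ls\cB,\quad[\dot v]_{r,2}\ls\cN,\quad|P^+\dot v|_{2\gamma-1,3}\ls\cK^2,\label{acc}\\
|A_0|_{\rho,\infty}\ls1,\qquad|A_0|_{1/2,\infty}+\|D_tA_0\|_\infty\ls\cB^2.\label{A0}
\end{gather}
\end{proposition}

\begin{proof}
We have $-\Delta p=Q:=\tr(\na v)^2+G$. With $\tilde p=p\circ Z$ and $\vp=|Z'|^2Q\circ Z$, the Green function of the disc gives
\[
\pa\tilde p(w)=-\frac1{4\pi}\int_\D\Big(\frac1{w-\xi}+\frac{\bar\xi}{1-w\bar\xi}\Big)\vp(\xi)\,d\xi,\qquad
|\vp|\ls|F'|^2+\big(1+|\na V^\flat|^2\big).
\]
Writing $y=1-|w|$, we get from \eqref{vL} and \eqref{vint}
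\begin{equation}\label{Fp}
|F'|\ls y^{\rho-1/2},\qquad|F'|\ls\cB y^{\delta-1/4},\qquad\|F'(we^{i\cdot})\|_4^2\ls\cN y^{r-1}.
\end{equation}
Lemma \ref{pot} now bounds $[\na\tilde p]_{\sigma,m}$ by $1$, $\cB$, $\cB^2$ and $\cN$ for $(\sigma,m)=(\rho,\infty)$, $(\frac14+\delta,\infty)$, $(\frac12,\infty)$ and $(r,2)$ respectively. We have $\dot v\circ Z=-\na\tilde p/\overline{Z'}-g\circ Z$, and $-A_0$ is the radial derivative of $\tilde p$ on the circle. Together with \eqref{HL} and Lemma \ref{grav}, this proves all the bounds except those for $P^+\dot v$ and $D_tA_0$.

By H\"older's inequality $|\dot v|_{\gamma-1/2,6}\ls\cK$. Take $X=\dot v$ in \eqref{pos}. The first term is $O_3(\cK^2\la^{3-2\gamma})$ by \eqref{basic}, \eqref{area} and \eqref{grad6}. So is the second, with both $\se$ and $\dot v^h-\dot v$ placed in $L^6$. This gives the bound for $P^+\dot v$.

It remains to bound $D_tA_0$. At $z=Z(w)\in\Ga_t$,
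\[
A_0=\int_{\Om_t}\Pi\,Q\,dx,\qquad\Pi=\frac1{2\pi}\Re\frac{w+\xi}{w-\xi},\qquad\xi=Z^{-1}(x).
\]
The preimages of fluid particles move in the disc with velocity $B=(V-Z_t)/Z'$. This field is tangent to the circle, $|B(0)|\ls1$, and $\bar\pa B=\bar\pa V/Z'$. Following Vekua \cite{V}, set
\[
B_1(w)=\frac1\pi\int_\D\Big(\frac{\bar\pa B(\xi)}{w-\xi}-\frac{w^3\,\overline{\bar\pa B(\xi)}}{1-w\bar\xi}\Big)d\xi .
\]
Then $\bar\pa B_1=\bar\pa B$, and $\Re(\bar wB_1)=0$ on the circle. Hence $B-B_1=c_0+ic_1w-\bar c_0w^2$ with $c_1$ real. Lemma \ref{pot} and \eqref{Fp} give $[B_1]_{1/2,\infty}\ls1$, and so also $|c_0|\ls1$. The rotation $ic_1w$ leaves $\Pi$ unchanged. When $x$ and $z$ both move with the fluid, we therefore have $|\frac d{dt}\Pi|\ls|x-z|^{-3/2}$. Since the flow preserves area,
\begin{equation}\label{DtA}
|D_tA_0|\ls\int_{\Om_t}\frac{|Q|}{|x-z|^{3/2}}+\frac{|D_tQ|}{|x-z|}\,dx .
\end{equation}
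Here $D_tQ=2\tr(\na v\,\na\dot v)$, because the cube of a traceless $2\times2$ matrix is traceless.

Consider a disc of radius $d/2$ whose centre has distance $d$ from $\Ga_t$. By \eqref{split} and \eqref{Fp}, the $L^4$ mean of $\na v$ over it is $\ls\min(d^{-1/2},\cB d^{\delta-1/4})$. The oscillation of $\dot v$ there is $\ls\cB d^{1/4+\delta}$. By the interior estimate for $\pa\dot v=\frac12\tr(\na v)^2$, the $L^2$ mean of $\na\dot v$ over the concentric disc of radius $d/4$ is $\ls\cB d^{\delta-3/4}$. A Whitney covering therefore bounds \eqref{DtA}, with $d=\operatorname{dist}(x,\Ga_t)$, by
\[
\cB^2\int_{\Om_t}\frac{d^{2\delta-1/2}}{|x-z|^{3/2}}+\frac{d^{2\delta-1}}{|x-z|}\,dx\ls\cB^2.\qedhere
\]
\end{proof}

\subsection{Estimates for $b$.}

The next lemma is the reason for using the coordinate $\be$. The function $M$ in its proof comes from Hunter, Ifrim and Tataru \cite{HIT}.

\begin{lemma}\label{blem}
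We have $|b^h-b|\ls\cB^2|h|\log(2+|h|^{-1})$ and $|J'(t)|\ls\cB^2$. Moreover $A\sim1$, and $A$ satisfies the bounds \eqref{A0}.
\end{lemma}

\begin{proof}
In this proof all projections refer to the variable $\al$, in which $D_t=\pa_t+b_0\pa_\al$. The function $Y=1/Z_\al$ has no frequencies below $-1$. Since $Z_t(t,0)=0$, the function $YZ_t$ has no negative frequencies. From $V=Z_t+b_0Z_\al$ we get $P^-b_0=P^-(YV)$, and also $D_tZ_\al=V_\al-Z_\al\pa_\al b_0$. Hence the real function
\[
M=\pa_\al b_0+2D_t\log|Z_\al|=2\Re(YV_\al)-\pa_\al b_0
\]
satisfies $P^-M=P^-(\bar Y\bar V_\al-VY_\al)$. Lemma \ref{young}, with exponents $\frac14+\delta$ and $\frac34+\delta$, gives
\[
P_\la^-M=\bar YP_\la^-\bar V_\al-VP_\la^-Y_\al+O(\cB^2).
\]
The first term is $O(1)$ by \eqref{split}, since $F$ does not contribute. The second is $O(1)$ for $\la=1$ and vanishes for $\la\ge2$. The same lemma with $h=2\pi$ shows that the mean of $M$ is $O(\cB^2)$. So $M$, and therefore $\be_\al M$, has norm $\ls\cB^2$ in $B^0_{\infty,\infty}$. Finally
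\[
\pa_\al b=D_t\be_\al+\be_\al\pa_\al b_0=\be_\al\,(M-J'/J).
\]
Integrating over $\T$ bounds $J'$. It follows that $b$, up to a constant, has Zygmund norm $\ls\cB^2$. The claims on $A=A_0/J$ follow from \eqref{A0} and $a\gtrsim1$.
\end{proof}

\section{Energy estimates.}

Fix a large dyadic $\la=1/\ve$ and put
\[
\mu=\cB^2\log\la,\qquad\sn=\cN\la^{1-r},\qquad\text{so that}\quad\cK^3\la^{4-3\gamma}=\cB^2\sn\la .
\]
Let $b_\ve$ and $A_\ve$ be $\ve$-averages of $b$ and $A$ with a nonnegative kernel of integral one. Define
\[
D=\pa_t+b_\ve\pa_\be,\qquad\zeta=Sz,\qquad\eta=Sv,\qquad\chi=S\dot v .
\]
By \eqref{Sb},
\begin{equation}\label{eta}
|\zeta_{\be\be}|\ls\la,\qquad|\eta_\be|\ls\la^{1/2-\rho},\qquad|\eta_\be|^2\ls\cB^2\la^{1/2},\qquad\|\eta_\be\|_6\ls\cK\la^{1-\gamma}.
\end{equation}

\begin{lemma}\label{comm}
We have $|\pa_\be b_\ve|+|DA_\ve|+\la|D\zeta-\eta|+|D(\zeta_\be)-\eta_\be|\ls\mu$, and
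\begin{align*}
D\eta&=\chi+O(\mu\la^{-1/2})=-iA_\ve\zeta_\be-g+O(\mu\la^{-1/2}),\\
D(\eta_\be)&=\chi_\be+O(\mu\la^{1/2})=-iA_\ve\zeta_{\be\be}+O(\mu\la^{1/2}).
\end{align*}
\end{lemma}

\begin{proof}
Lemma \ref{blem} gives $|b^h-b_\ve|\ls\mu\ell$ and $|\pa_\be b_\ve|\ls\mu$. For any $\ve$-average $\cT$,
\[
D\cT\vp-\cT D_t\vp=b_\ve\cT\vp_\be-\cT(b\vp_\be).
\]
For $\vp=z$ the right side is $O(\mu\ve)$, because $z_\be$ is bounded. For $\vp=v$ it is $O(\mu\ve^{1/2})$, and for $\vp=A$ it is $O(\mu)$. To see this, replace $b_\ve$ by $b$ and use Lemma \ref{young} with $b\in C^{1-\rho/2}$ and $v\in C^{1/2+\rho}$ or $A\in C^\rho$. We apply these bounds with $\cT=S$, with $\cT=\ve\pa_\be S$, and with the average defining $A_\ve$. The expressions for $\chi$ and $\chi_\be$ follow from \eqref{bdry}, $|A^h-A_\ve|\ls\cB^2\ell^{1/2}$ and $|g_\be|\ls1$.
\end{proof}

\subsection{The unknowns.}

Let $f(x)=x^{-3}$ and $f^{(-1)}(x)=-\frac12x^{-2}$. For $0\le j\le k\le3$ define
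\[
I_{jk}(t,\be)=\int_{\Om_t}f^{(k)}(x-\zeta)\,(v(x)-\eta)^j\,dx,\qquad
I_g=\int_{\Om_t}f'(x-\zeta)\,(g(x)-g(z))\,dx .
\]
Put $u_j=I_{jj}$ and
\[
U=\zeta_\be^3u_0,\qquad U_1=\zeta_\be^3u_1+3\zeta_\be^2\eta_\be u_0,\qquad R=\zeta_\be^3u_2+6\zeta_\be^2\eta_\be u_1 .
\]

\begin{lemma}\label{size}
We have
\begin{gather}
\|I_{0k}\|_2\ls\sn\la^k,\quad\|I_{1k}\|_2\ls\sn\la^{k-1/2},\quad\|I_{2k}\|_2\ls\sn\la^{k-1-\rho'},\quad\|I_g\|_2\ls\sn\la^{1/2},\label{I}\\
\|u_3\|_2+\|\eta_\be u_2\|_2\ls\cB^2\sn\la,\qquad\|R\|_2\ls\sn\la^{1-\rho'},\qquad\|R\|_\infty\ls\sn\la^{3/2-\rho}.\label{R}
\end{gather}
Also $\|U\|_2+\la^{-1/2}\|U_1\|_2+\la^{-1}\|U_\be\|_2\ls\sn$, and
\begin{align}
U-\pi i|z_\be|^2\pa_\be\cH\theta&\quad\text{is both }O_2(\sn\la^{-\rho'})\text{ and }O_\infty(\sn\la^{1/2-\rho}),\label{U}\\
U_1-\pi i\,\pa_\be\cH q&=O_2(\sn\la^{1/2-\rho}).\label{U1}
\end{align}
\end{lemma}

\begin{proof}
Since $d\bar z=\bar\tau^2dz$ on $\Ga_t$, \eqref{S1} and Cauchy's theorem give
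\begin{equation}\label{I0}
I_{0k}=\frac i2\int_{-\pi}^\pi f^{(k-1)}(z^h-\zeta)\big[(\bar\tau^h)^2-\bar\tau^2\big]z_\be^h\,dh .
\end{equation}
Hence $\|I_{0k}\|_2\ls\cN\int\ell^{r-k-2}dh\ls\sn\la^k$. The bracket equals $-2i\bar\tau^2(\theta^h-\theta)+O(\ell^\rho|\theta^h-\theta|)$. Freezing, with $\se\ls\ell^\rho$, and using \eqref{flat}, we find
\[
U=\pi i|z_\be|^2\pa_\be\cH\theta+O\Big(1+\int_{-\pi}^\pi\ell^{\rho-2}|\theta^h-\theta|\,dh\Big).
\]
Here the linear part of $\theta$ contributes $\int_{-\pi}^\pi h(h+i\ve)^{-2}dh=O(1)$. This proves \eqref{U}, since $\theta^h-\theta$ is both $O_2(\cN\ell^r)$ and $O_\infty(\cN\ell^{r-1/2})$, and $r+\rho'<1$.

In $I_{1k}$ we replace $\eta$ by $v(z)$ and apply \eqref{S2}. The result is
\[
I_{1k}=-\int_{-\pi}^\pi f^{(k-1)}(z^h-\zeta)\,\Im\big(\bar z_\be^h(v^h-v)\big)\,dh+O(\la^{-1/2-\rho})\,I_{0k}.
\]
We freeze, placing $\se$ in $L^2$. Then we replace $\Im(\bar z_\be(v^h-v))$ by $\int_\be^{\be+h}q$, using Lemma \ref{young}. Each step costs $\cN\int\ell^{r+\rho-k-3/2}dh\ls\sn\la^{k-1/2-\rho}$ in $L^2$. An integration by parts in $h$ and \eqref{flat} now give
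\begin{equation}\label{I1}
I_{1k}=(-1)^{k-1}\pi i\,z_\be^{-k-2}\,\pa_\be^k\cH q+O_2(\sn\la^{k-1/2-\rho}).
\end{equation}
Since $\|\pa_\be^k\cH q\|_2\ls\sn\la^{k-1/2}$, this bounds $I_{1k}$. The same argument applies to $I_g$, with $\Im(\bar z_\be g_\be)$ in place of $q$. The required bounds on $g$ are those of Lemma \ref{grav}, and $\dv g=G$ adds only the term $-Gu_0$.

Formula \eqref{U1} follows from \eqref{I1}, \eqref{eta} and $|\zeta_\be-z_\be|\ls\la^{-\rho}$. The bound for $U_\be$ follows from $\pa_\be u_0=-\zeta_\be I_{01}$.

The remaining bounds need no cancellation, and we use \eqref{area}, \eqref{vL} and \eqref{vint}. Placing both factors $v-\eta$ in $L^4$ bounds $I_{2k}$. Placing all factors in $L^6$ gives $\|u_3\|_2\ls\cK^3\la^{4-3\gamma}$ and $\|u_2\|_3\ls\cK^2\la^{3-2\gamma}$. Finally $[v]_{r,\infty}\ls\cN$ and $[v]_{1/2+\rho,\infty}\ls1$ give $|u_1|\ls\sn\la$ and $|u_2|\ls\sn\la^{3/2-\rho}$. With \eqref{eta} we obtain \eqref{R}.
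\end{proof}

\subsection{The equations.}

The source $R$ below is too large to be treated as an error. Its derivative $DR$ has a cancellation, however, and this will let us integrate by parts in time.

\begin{proposition}\label{sys}
We have
\begin{align}
DU&=U_1+O_2(\mu\sn),\label{eq1}\\
DU_1+iA_\ve U_\be&=R+O_2(\mu\sn\la^{1/2}),\label{eq2}\\
DR&=O_2(\mu\sn\la).\label{eq3}
\end{align}
\end{proposition}

\begin{proof}
In area integrals we omit the argument $x-\zeta$ of $f$. Since the flow preserves area, for $j=0,1,2$
\begin{equation}\label{Du}
Du_j=u_{j+1}+(\eta-D\zeta)I_{j,j+1}+j\int_{\Om_t}f^{(j)}(v-\eta)^{j-1}(\dot v-D\eta)\,dx .
\end{equation}
By Lemma \ref{comm} and \eqref{I}, the middle term is $O_2(\mu\sn\la^{j/2})$. The case $j=0$, together with $D(\zeta_\be)=\eta_\be+O(\mu)$, gives \eqref{eq1}.

Because $p=0$ on $\Ga_t$, we have $\int f'\,\na p\,dx=2\int\bar\pa(f'p)\,dx=0$. Hence $\int f'\dot v\,dx=-I_g-g(z)I_{01}$. Using Lemma \ref{comm} for $D\eta$ and $\pa_\be u_0=-\zeta_\be I_{01}$, we get
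\[
Du_1+iA_\ve\pa_\be u_0=u_2+O_2(\mu\sn\la^{1/2}).
\]
By the product rule,
\begin{align*}
DU_1+iA_\ve U_\be={}&\zeta_\be^3(Du_1+iA_\ve\pa_\be u_0)+3\zeta_\be^2\big(u_1D(\zeta_\be)+\eta_\be Du_0\big)\\
&+\big[6\zeta_\be\eta_\be D(\zeta_\be)+3\zeta_\be^2\big(D(\eta_\be)+iA_\ve\zeta_{\be\be}\big)\big]u_0 .
\end{align*}
The first line is $R+O_2(\mu\sn\la^{1/2})$. The square bracket is $O(\mu\la^{1/2})$ by \eqref{eta} and Lemma \ref{comm}. This proves \eqref{eq2}.

We turn to \eqref{eq3}. We have
\[
DR=\zeta_\be^3Du_2+6\zeta_\be^2\big(u_1D(\eta_\be)+\eta_\be Du_1\big)+\big(3\zeta_\be^2u_2+12\zeta_\be\eta_\be u_1\big)D(\zeta_\be).
\]
Insert \eqref{Du}, and replace $D\eta$, $D(\eta_\be)$ and $D(\zeta_\be)$ by $\chi$, $\chi_\be$ and $\eta_\be$. By Lemma \ref{comm} and \eqref{I}, the errors are $O_2(\mu\sn\la)$. So are the terms $u_3$, $\eta_\be u_2$ and $\eta_\be^2u_1$, by \eqref{R} and \eqref{eta}. What remains is $\zeta_\be^2\Sigma$, where
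\[
\Sigma=\int_{\Om_t}2\zeta_\be f''(v-\eta)(\dot v-\chi)+6\chi_\be f'(v-\eta)+6\eta_\be f'(\dot v-\chi)\,dx .
\]
Here $v-\eta$ and $\dot v-\chi$ are factors, not arguments of $f$. We apply \eqref{S1} to each term.

{\it The area terms.} By \eqref{basic} they are bounded by
\[
\int_{\Om_t}\Big(\frac{|\dot v-\chi|}{|x-\zeta|^4}+\frac{|\chi_\be|}{|x-\zeta|^3}\Big)|\omega|\,dx
+\int_{\Om_t}\Big(\frac{|v-\eta|}{|x-\zeta|^4}+\frac{|\eta_\be|}{|x-\zeta|^3}\Big)|\na v|^2\,dx .
\]
By \eqref{area} and $[\dot v]_{r,2}\ls\cN$, the first integral is $O_2(\cN\la^{2-r})=O_2(\sn\la)$. In the second we place $v-\eta$ and $\eta_\be$ in $L^6$ and use \eqref{grad6} with $n=4-\gamma$ and $n=3$. It is $O_2(\cK^3\la^{4-3\gamma})=O_2(\cB^2\sn\la)$.

{\it The boundary term.} This is
\[
-3i\int_{-\pi}^\pi\Big[\frac{\zeta_\be(v^h-\eta)(\dot v^h-\chi)}{(z^h-\zeta)^4}-\frac{\chi_\be(v^h-\eta)+\eta_\be(\dot v^h-\chi)}{(z^h-\zeta)^3}\Big]\bar z_\be^h\,dh .
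\]
Since $|v|_{3/4,\infty}+|\dot v|_{1/4,\infty}\ls\cB$, each term of the integrand is $\ls\cB^2\la^{3/4}\ell^{-9/4}$. Freezing therefore costs $\cB^2\cN\la^{3/4}\int\ell^{r-9/4}dh\ls\cB^2\sn\la$ in $L^2$. Extending the frozen integral to $\R$ costs $O(\cB^2\la^{3/4})$. Because $\int_\R(h+i\ve)^{-2}dh=0$, the result is $-3i\bar z_\be z_\be^{-3}\cQ(v,\dot v)$, where
\[
\cQ(\vp_1,\vp_2)=\int_\R\frac{\vp_1^\sharp\,\vp_2^\sharp}{(h+i\ve)^4}\,dh,\qquad
\vp^\sharp(\be,h)=\vp^h-S\vp-(h+i\ve)(S\vp)_\be .
\]

Suppose that $\vp$ has no positive frequencies. Then it extends boundedly and holomorphically to the lower half-plane, and $S\vp(\be)=\vp(\be-i\ve)$. So $\vp^\sharp$ is holomorphic for $\Im h<0$, grows at most linearly, and has a double zero at $h=-i\ve$. By Cauchy's theorem $\cQ$ vanishes on any pair of such functions. Consequently
\[
\cQ(v,\dot v)=\cQ(P^+v,\dot v)+\cQ(v-P^+v,P^+\dot v).
\]
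By \eqref{Sb}, $\|\vp^\sharp(\cdot,h)\|_m\ls\ell\la^{1-\sigma}|\vp|_{\sigma,m}$. By \eqref{vplus}, $P^+v$ is log-Lipschitz with norm $\ls\cB^2$, so $|(P^+v)^\sharp|\ls\mu\ell$. Using \eqref{vL}, \eqref{acc} and $\int_\R\ell^{-2}dh=2\la$, we conclude that
\[
\|\cQ(v,\dot v)\|_2\ls\la\big(\mu\,\cN\la^{1-r}+\cK\la^{1-\gamma}\,\cK^2\la^{2-2\gamma}\big)\ls\mu\sn\la.\qedhere
\]
\end{proof}

\subsection{The energy.}

Define
\[
\cE_\la(t)=\int_\T\frac{|U_1|^2-2\Re(R\bar U)}{A_\ve}+\Re(iU_\be\bar U)\,d\be .
\]
This does not depend on $r$.

\begin{lemma}\label{en}
We have $|\cE_\la|\ls\sn^2\la$, $|\cE_\la'|\ls\mu\sn^2\la$ and
\[
\la^3\|P^-_\la\theta\|_2^2+\la^2\|P^-_\la q\|_2^2\ls|\cE_\la|+\sn^2\la^{1-\rho'}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{size}. Since $b_\ve$ is real,
$\frac d{dt}\int\Re(iU_\be\bar U)=2\Re\int iU_\be\overline{DU}$.
For the other term we use $\frac d{dt}\int\Psi=\int D\Psi+\Psi\,\pa_\be b_\ve$ and Lemma \ref{comm}. Thus
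\[
\cE_\la'=2\Re\int\frac{\bar U_1DU_1-R\,\overline{DU}-\bar U\,DR}{A_\ve}+iU_\be\overline{DU}\,d\be+O(\mu\sn^2\la).
\]
When we insert Proposition \ref{sys}, the terms $R\bar U_1/A_\ve$ and $iU_\be\bar U_1$ cancel. The others are $O(\mu\sn^2\la)$.

For the last bound we first estimate $P^+U$. Only the frequencies $\gtrsim\nu$ of $|z_\be|^2$ contribute to $P^+(|z_\be|^2\pa_\be\cH P_\nu^-\theta)$, and that part of $|z_\be|^2$ is $O(\nu^{-\rho'})$. So \eqref{U} gives
\[
\|P^+U\|_2\ls\sn\la^{-\rho'}+\cN\sum_\nu\nu^{1-r-\rho'}e^{-\ve\nu/2}\ls\sn\la^{-\rho'}.
\]
In $\int\Re(iU_\be\bar U)=-2\pi\sum_nn|\widehat U(n)|^2$, the terms with $n>0$ therefore have total size at most $\|P^+U\|_2\|U_\be\|_2\ls\sn^2\la^{1-\rho'}$. The term $R\bar U$ obeys the same bound, by \eqref{R}. Hence
\[
\|U_1\|_2^2+\la\sum_{\nu\sim\la}\|P_\nu^-U\|_2^2\ls|\cE_\la|+\sn^2\la^{1-\rho'}.
\]
We conclude by \eqref{inv}, \eqref{U}, \eqref{U1} and Lemma \ref{loc} with $\vp=|z_\be|^{-2}$ and $\psi$ the identity.
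\end{proof}

\begin{proposition}\label{energy}
Let $\frac12<r_1<r_0<1$ and $\cA\le K$ on $[0,T]$. There is $c_*\in(0,1]$, depending only on $K,G,\rho,\delta,r_0,r_1$, such that $\int_0^T\cB^2dt\le c_*$ implies $\sup_{[0,T]}\cN_{r_1}\ls\cN_{r_0}(0)$.
\end{proposition}

\begin{proof}
Since $T\le c_*$, one choice of origin serves for the whole interval. For a large $\kappa$ to be fixed, let
\[
r(t)=r_0-\kappa\int_0^t\cB^2\,dt',\qquad\cN^*=\sup_{[0,T]}\cN_{r(t)}(t)<\infty .
\]
We take $c_*\le(r_0-r_1)/\kappa$, so that $r(t)\in[r_1,r_0]$. We use Lemma \ref{en} at time $t$ with $r=r(t)$. As $\int_0^t\mu\la^{-2r(t')}dt'\le\la^{-2r(t)}/(2\kappa)$, we get
\[
|\cE_\la(t)|\ls\big(\cN_{r_0}(0)^2+\kappa^{-1}\cN^{*2}\big)\la^{3-2r(t)}.
\]
Let $\rho'$ take its value for $r=r_0$, and let $\la_0$ be large. For $\la\ge\la_0$ it follows that
\[
\la^{r(t)}\|P^-_\la\theta\|_2+\la^{r(t)-1/2}\|P^-_\la q\|_2\ls\cN_{r_0}(0)+\big(\kappa^{-1/2}+\la_0^{-\rho'/2}\big)\cN^* .
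\]
For $\la<\la_0$ we have $\|P_\la\theta\|_2\ls1$. Lemma \ref{young} with exponents $\frac12$ and $\frac12+\rho$ bounds the mean of $q$ and $\la^{-1}\|P_\la q\|_2$ by $C|z_\be|_{1/2,2}$. This is $\ls(\cN^*)^{1/(2r_1)}$, since $\|z_\be^h-z_\be\|_2\ls\min(1,\cN^*|h|^{r_1})$. Altogether
\[
\cN^*\ls\cN_{r_0}(0)+\big(\kappa^{-1/2}+\la_0^{-\rho'/2}\big)\cN^*+\la_0^2\,(\cN^*)^{1/(2r_1)},
\]
with a constant independent of $\kappa$ and $\la_0$. Choose both large and use $2r_1>1$.
\end{proof}

\subsection{Dispersion.}

Bernstein's inequality would give the next estimate with $\frac12$ in place of $\frac7{16}$.

\begin{proposition}\label{disp}
Let $\rho=\frac18$. Suppose that $\cA\le K$ and $\cN_r\le\cN^*$ on $[0,T]$, and that $\int_0^T\cB^2dt\le c_*$. Then for large $\la$
\[
\|P^-_\la\theta\|_{L^4([0,T];L^\infty)}+\la^{-1/2}\|P^-_\la q\|_{L^4([0,T];L^\infty)}\ls\cN^*\la^{7/16-r}\log\la .
\]
\end{proposition}

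\begin{proof}
Here we let $\sn=\cN^*\la^{1-r}$. Divide $[0,T]$ into $O(\la^{1/4}\log\la)$ intervals $I=[t_0,t_1]$ with
\[
|I|\le\int_I\mu\,dt\le\la^{-1/4}.
\]
It suffices to prove the estimate on each $I$ with right side $\cN^*\la^{3/8-r}$, and then to sum fourth powers.

On $I$ we substitute $\be=\psi(t,y)$, where $\psi_t=b_\ve(t,\psi)$ and $\psi_y=A_\ve(t_0,\psi)/c_0$ at $t=t_0$. The constant $c_0\sim1$ is chosen so that $\psi$ is a diffeomorphism of $\T$. Then $D$ becomes $\pa_t$ and $A_\ve\pa_\be$ becomes $c\,\pa_y$, with $c=A_\ve(t,\psi)/\psi_y$. Lemma \ref{comm} gives $|\pa_t\log c|\ls\mu$, so $|c-c_0|\ls\la^{-1/4}$ on $I$. Since $|A_\ve|_{\rho,\infty}\ls1$, each $\psi(t,\cdot)$ satisfies the hypotheses of Lemma \ref{loc}. Denoting composition with $\psi$ by a tilde, we also have
\[
\int_I\|(c-c_0)\tilde U_y\|_2\,dt\ls\la^{-1/2}\,\sn\la .
\]

On negative frequencies $ic_0\pa_y=L^2$, with $L$ as in Lemma \ref{str}. For $\nu\sim\la$ set
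\[
W_\pm=P_\nu^-\tilde U_1\pm i\big(LP_\nu^-\tilde U-L^{-1}P_\nu^-\tilde R\big).
\]
By Lemma \ref{size} and Proposition \ref{sys},
\[
\|W_\pm(t_0)\|_2+\int_I\|(\pa_t\mp iL)W_\pm\|_2\,dt\ls\sn\la^{1/2}.
\]
Lemma \ref{str} and Duhamel's formula give $\|W_\pm\|_{L^4(I;L^\infty)}\ls\sn\la^{7/8}$. By \eqref{R}, also $\|L^{-1}P_\nu^-\tilde R\|_\infty\ls\sn\la^{7/8}$. Hence
\[
\|P_\nu^-\tilde U\|_{L^4(I;L^\infty)}+\la^{-1/2}\|P_\nu^-\tilde U_1\|_{L^4(I;L^\infty)}\ls\sn\la^{3/8}.
\]
Lemma \ref{loc} transfers this bound to $P_\la^-(|z_\be|^{-2}U)$ and $\la^{-1/2}P_\la^-U_1$, because $\frac12-\rho=\frac38$. Now use \eqref{inv}, the $L^\infty$ bound in \eqref{U}, and Bernstein's inequality for the error in \eqref{U1}. We obtain the same bound for $\la P_\la^-\theta$ and $\la^{1/2}P_\la^-q$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

Take $\rho=\frac18$, $r_0=s-1$, $s'-1<r_1<r_0$ and $0<\delta<\min(\frac18,r_1-\frac{11}{16})$.

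At $t=0$ the quantities $\Lambda$, $\|\tau\|_{C^{1/8}}$ and $\cN_{r_0}$ are bounded in terms of $E_*$. By \eqref{vq} and Bernstein's inequality, $|v|_{r_0,\infty}\le C(E_*)(1+|v|_{5/8,\infty})$. Interpolating with $\|v\|_\infty\le E_*$ gives $\cA(0)\le K_0=K_0(E_*)$.

Let $\cA^\circ$ be $\cA$ without the term $\|1/a\|_{L^\infty}$. Assume that on some interval $[0,t_1]\subset[0,T_1]$
\begin{equation}\label{boot}
\cA^\circ\le K_1,\qquad a\ge K_2^{-1},\qquad\int_0^{t_1}\cB^2dt\le c_*,
\end{equation}
where $c_*$ belongs to $K=K_1+K_2$. We shall choose $K_1$, then $K_2$, then $T$, so that each inequality improves by a factor of two. By continuity, \eqref{boot} and its consequences then hold on $[0,T_1]$. In the rest of the proof implicit constants may depend on $E_*,K_1,K_2$, but not on $T$.

Proposition \ref{energy} gives $\cN_{r_1}\ls1$, and hence $E_{s'}\ls1$. By Proposition \ref{disp} and \eqref{vq}, for large $\la$
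\[
\la^{1/4+\delta}\|P_\la\theta\|_{L^4L^\infty}+\la^{3/4+\delta}\|P_\la v\|_{L^4L^\infty}\ls\la^{11/16+\delta-r_1}\log\la+\la^{\delta-1/4}.
\]
This is summable in $\la$, so $\int_0^{t_1}\cB^4dt\ls1$ and $\int_0^{t_1}\cB^2dt\ls T^{1/2}$. For small $T$ the third inequality in \eqref{boot} improves.

Next, $\|\tau\|_{C^{r_1-1/2}}+\|v\|_{C^{r_1}(\Ga_t)}\ls1$ by \eqref{vL}, and $r_1>\frac58$. So there is a small $d\gtrsim1$ with the following property. For two points of $\Ga_t$ within distance $4d$, the shorter arc is at most twice the chord, and the H\"older quotients occurring in $\cA^\circ$ are at most $1$.

For other pairs we follow the particles. Their positions and velocities change by $O(T)$, by \eqref{acc}. The tangent at a particle changes by $O(T^{1/16})$, since up to this error it is the direction of the chord to the particle initially at distance $T^{1/2}$ ahead. Let $T$ be small in terms of $d$. Then a distance between particles which is at least $d/2$ at some time changes by at most a factor of $2$. The H\"older quotients of such a pair stay below $2K_0+1$. An arc of initial length at least $d$ can be cut into pieces of initial length between $d$ and $2d$. Comparing each piece with its chord shows that the length of the arc changes by at most a factor of $8$. Since $\|\omega\|_{L^\infty}$ is conserved, we conclude that $\cA^\circ\le C_0K_0$ with an absolute constant $C_0\ge1$. We take $K_1=2C_0K_0$.

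Finally, $K_3^{-1}\le|Z'|\le K_3$, where $K_3$ depends only on $K_1$. Initially $A_0\ge(E_*K_3)^{-1}$. By \eqref{A0}, $A_0$ changes by $O(T^{1/2})$ along a particle. For small $T$ we get $a=A_0/|Z_\al|\ge(2E_*K_3^2)^{-1}$, and we take $K_2=4E_*K_3^2$. \qed

\subsection{Proof of Theorem \ref{crit} and Corollary \ref{cor}.}

Take $r_0=0.99$ and $r_1=0.98$. The constant $c_*$ does not depend on $\cN$, so Proposition \ref{energy} applies on $[t_0,T_*)$ when $t_0$ is close to $T_*$. Thus $\cN_{r_1}$ is bounded up to $T_*$. By \eqref{vL} so is $\cA_{1/8}$, and from now on we take $\rho=\frac18$. Since $r_1-\frac7{16}>\frac12$, Proposition \ref{disp}, applied near $T_*$, shows that
\[
\Theta(t)=1+\|\tau\|_{C^{1/2}}+\sum_\la\|P^-_\la q\|_\infty
\]
belongs to $L^4$ near $T_*$.

We finish with the argument of Beale, Kato and Majda \cite{BKM}. By \eqref{I0}, $|u_0|\ls\la^{1-\rho}$. Subtracting $\omega(z)$ from $\omega$ in the definition of $\omega_\la$ therefore gives $\omega_\la\ls\min(1,\la^{-\rho}\|\omega\|_{C^\rho})$. Summing \eqref{vq},
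\[
\|v_\be\|_\infty\le C\Theta+C\log(2+\|\omega\|_{C^\rho}).
\]
The Beurling transform of $1_\D$ vanishes in $\D$, so
\[
|\bar\pa V^\flat(w)|\ls\int_\D\frac{|\pa V(\xi)-\pa V(w)|}{|\xi-w|^2}\,d\xi\ls\log(2+\|\omega\|_{C^\rho}).
\]
By the maximum principle for $F'$ in \eqref{split}, it follows that
\[
\|\na v\|_{L^\infty}\le C\Theta+C\log(2+\|\na\omega\|_{L^\infty}).
\]
Since $D_t\omega=0$, we have $\|\na\omega(t)\|_{L^\infty}\le\|\na\omega(0)\|_{L^\infty}\exp\int_0^t\|\na v\|_{L^\infty}$. Gronwall's inequality gives \eqref{lip}.

For $G=0$, it is proved in \cite{IPTT} that data with $v,\Ga\in H^k$, $k>2$, and $a>0$ have a unique local solution in that class. By \cite[Theorem 1.7]{IPTT}, this solution can be continued as long as the following hold: $a$ is bounded below; the domain has uniform thickness, so that $\Ga_t$ is a single graph in discs of a fixed radius; $\|v\|_{C^{1/2+\rho}(\Om_t)}+\|\Ga_t\|_{C^{1,\rho}}$ is bounded for some $\rho>0$; and $\|v\|_{W^{1,\infty}(\Om_t)}+\|\Ga_t\|_{C^{1,1/2}}$ is integrable in time. The first three conditions follow from the bound for $\cA_\rho$ and \eqref{vint}, and the last from \eqref{lip}. They do not involve $k$, so the solution extends smoothly.

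If the maximal smooth solution with $E_s(0)\le E_*$ had lifespan $T_*\le T$, then Theorem \ref{main} would supply the hypotheses of Theorem \ref{crit}. The solution would extend past $T_*$, a contradiction. \qed

\appendix

\section{Proofs of the four inequalities.}

\begin{proof}[Proof of Lemma \ref{young}]
Let $Y(\be,h)=\int_\be^{\be+h}(\vp-\vp(\be))X'$. Then
\[
Y(\be,2h)=Y(\be,h)+Y(\be+h,h)+(\vp^h-\vp)(X^{2h}-X^h),
\]
so $\|Y(\cdot,2h)\|_m\le2\|Y(\cdot,h)\|_m+K|h|^{\sigma+\sigma'}$. By smoothness $2^j\|Y(\cdot,2^{-j}h)\|_m\to0$. Iterating and using $\sigma+\sigma'>1$ gives the first claim. The second follows from
\[
\cT(\vp X')-\vp\,\cT X'=-\ve^{-1}\int_\R\sk'(h)\,Y(\cdot,\ve h)\,dh.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{pot}]
Since $|1-w\bar\xi|\ge|w-\xi|$, both kernels are bounded by $|w-\xi|^{-1}$. Their differences at $w_1$ and $w_2$ are bounded by $d\,|w_1-\xi|^{-1}|w_2-\xi|^{-1}$, where $d=|w_1-w_2|$. These majorants are invariant under simultaneous rotation of all variables.

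Suppose that a measure on $\D$ gives mass $\ls K\varrho^{1+\sigma}$ to every disc of radius $\varrho$. Then the first majorant has integral $\ls K$. The second has integral $\ls Kd^\sigma$ over $|\xi-w_1|\le2d$, where we bound it by $|w_1-\xi|^{-1}+|w_2-\xi|^{-1}$. Over the rest its integral is $\ls Kd\sum_{j\ge1}(2^jd)^{\sigma-1}\ls Kd^\sigma$.

The measure $\vp_2\,d\xi$ is of this kind by H\"older's inequality, and this gives a pointwise bound. For $\vp_1$ we use Minkowski's inequality and the measure $\|\vp_1(\xi e^{i\cdot})\|_m\,d\xi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{loc}]
Lift $\psi$ to $\R$ and put $\vp_1=(\vp\circ\psi)\psi'$. If $\sk$ is the kernel of $P_\la^-$, then
\[
P_\la^-(\vp U)(\psi(y))=\int_\R\la\,\sk\big(\la(\psi(y+h)-\psi(y))\big)\,\vp_1(y+h)\,(U\circ\psi)(y+h)\,dh .
\]
Replace the kernel by $\la\,\sk(\la\psi'(y)h)\,\vp_1(y)$. The difference is $O(\la^{1-\rho}(1+\la|h|)^{-2})$, and it contributes the last term of the estimate. The new kernel annihilates every frequency $n$ of $U\circ\psi$ except those with $-n\sim\la$. We may therefore replace $U\circ\psi$ by $\sum_{\nu\sim\la}P_\nu^-(U\circ\psi)$, and then bound the kernel by $C\la(1+\la|h|)^{-2}$.
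\end{proof}

\begin{proof}[Proof of Lemma \ref{str}]
Let $\vartheta\in C_c^\infty(-\infty,0)$ be real and equal to $1$ on $[-2,-\frac12]$. For $|t|\le1$, van der Corput's lemma gives
\[
\Big|\int_\R\vartheta(n/\nu)^2\,e^{i(ny\pm t\sqrt{c_0|n|})}\,dn\Big|\ls\nu^{3/4}|t|^{-1/2}.
\]
When $|y|$ exceeds a large constant, two integrations by parts bound the integral by $C|y|^{-2}$. By Poisson summation the periodic kernel is also $O(\nu^{3/4}|t|^{-1/2})$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality from $L^{4/3}_t$ to $L^4_t$ finish the proof.
\end{proof}

\end{document}
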